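# Singular support and character sheaves on loop groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a connected reductive group over $\mathbb C((t))$. We prove the Mirković–Vilonen theorem for its loop group: a conjugation-equivariant sheaf is a tame character sheaf if and only if its singular support is topologically nilpotent. We also treat arbitrary depth. The singular support computes the Moy–Prasad depth, and the equivariant exponential sheaves with singular support in a polar subset are exactly those induced from the corresponding Yu subgroup.

## Introduction

### 0.1. On the microlocal theory of character sheaves

Lusztig's character sheaves on a complex reductive group have three descriptions. They arise from the Hecke category by the horocycle transform. They arise from cuspidal data by parabolic induction. Finally, they are the equivariant sheaves with nilpotent singular support. The third description was conjectured by Laumon and Lusztig and proved by Mirković–Vilonen [MV] and Ginzburg [Gi]. It is the only one that does not refer to a construction, and it is the model for the category of automorphic sheaves in [AGKRRV].

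For loop groups, the first two descriptions have recently been established and compared by He–Heleodoro–Zhu [HHZ]. The microlocal question was raised by Bouthier [Bou], who bounded the singular support of the affine Grothendieck–Springer sheaves on the loop Lie algebra. To our knowledge, no converse was available. We prove the third description for loop groups, in both directions and in every depth.

### 0.2. Characterization of tame character sheaves

Let $G$ be a connected reductive group over $F=\mathbb C((t))$, with Lie algebra $\mathfrak g$ and loop group $\mathcal LG$. An invariant form and the residue against $dt/t$ identify $T^*\mathcal LG$ with $\mathcal LG\times\mathfrak g$. Let $\mathcal N\subset\mathfrak g$ be the cone of topologically nilpotent elements.

The category $\mathcal D(\mathcal LG)$ of $\ell$-adic sheaves [BKV] is the ind-completion of the category of constructible complexes. Each such complex lives on a scheme of finite type, so it has a singular support in the usual sense. Let $Z\subset\mathfrak g$ be an invariant cone. We say that an object of $\mathcal D([\mathcal LG/\mathcal LG])$ *has singular support in $Z$* if its pullback to $\mathcal LG$ is a filtered colimit of constructible complexes with singular support in $\mathcal LG\times Z$. Equivalently, the pullback vanishes in the ind-completed Verdier quotient by these complexes, which is the microlocalization away from $Z$.

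Pullback to $\mathcal LG$ has a left adjoint $\operatorname{ch}$. The category of *tame character sheaves* is generated under colimits by the objects $\operatorname{ch}(K)$, where $K$ is constructible and Iwahori-monodromic on both sides.

**Theorem 0.2.1.** *An object of $\mathcal D([\mathcal LG/\mathcal LG])$ has singular support in $\mathcal N$ if and only if it is a tame character sheaf.*

By [HHZ, Thm. 1.3], tame character sheaves form the categorical trace of the monodromic affine Hecke category, and they can be recognized on each Newton stratum. We deduce the following. It is the only statement of this article that depends on [HHZ].

**Corollary 0.2.2.** *The categorical trace of the monodromic affine Hecke category is the category of sheaves on $[\mathcal LG/\mathcal LG]$ with singular support in $\mathcal N$. For $G$ semisimple and simply connected, a sheaf supported on the compact elements has singular support in $\mathcal N$ if and only if it is generated by parahoric inductions of Lusztig's character sheaves.*

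### 0.3. On positive depth

**0.3.1. Main statements.** For rational $r\ge0$, let $\mathfrak g_{\ge-r}$ be the set of elements whose eigenvalues in a faithful representation have valuation at least $-r$.

**Theorem 0.3.2.** *The objects of $\mathcal D([\mathcal LG/\mathcal LG])$ with singular support in $\mathfrak g_{\ge-r}$ form the subcategory generated by the $\operatorname{ch}(K)$, where $K$ is constructible and bi-equivariant for some Moy–Prasad subgroup $G_{x,r+}$.*

To see more than the depth, we use exponential sheaves, whose singular support need not be conic (§1.2). Let $\lambda\in\mathfrak g$ be a semisimple element whose eigenvalues involve only negative powers of $t$. Let $Z_\lambda$ be the set of elements whose semisimple part is geometrically conjugate to $\lambda+\eta$, with $\eta$ topologically nilpotent and commuting with $\lambda$. To $\lambda$ and a generic point of the building of its centralizer, one attaches a Yu subgroup $J$ (§2.2). For $\lambda=0$, we have $Z_\lambda=\mathcal N$ and $J$ is an Iwahori subgroup.

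**Theorem 0.3.3.** *The exponential sheaves on $[\mathcal LG/\mathcal LG]$ with singular support in $Z_\lambda$ form the subcategory $\mathrm{CS}_\lambda$ generated by the $\operatorname{ch}(K)$, where $K$ is constructible and $(J,\lambda)$-monodromic on both sides. In particular, $\mathrm{CS}_\lambda$ does not depend on the choice of $J$. If $\lambda$ and $\lambda'$ are not geometrically conjugate, then $\mathrm{CS}_\lambda$ and $\mathrm{CS}_{\lambda'}$ are orthogonal.*

All three theorems follow from Theorem 3.1.2. That theorem concerns constructible complexes on any separated ind-scheme of ind-finite type with an action of $\mathcal LG$, and it assumes no equivariance.

Characteristic zero is essential. In characteristic $p$, Artin–Schreier sheaves on the arc group of $\mathbb G_m$ have nilpotent singular support and are not tame.

**0.3.4. Relations with other works.** The sets $Z_\lambda$ are the polar subsets of Ngô–Yun [NY] with zero residue term; monodromy replaces the residue here. Ngô and Yun use these sets to define character sheaves on the loop Lie algebra by Fourier transform. Theorem 0.3.3 shows that on the group, singular support takes the place of Fourier support. A $p$-adic counterpart of Theorem 0.3.2 is the description of the depth projector in [BeKV].

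Dhillon–Færgeman [DF] study singular support for categorical representations of finite-dimensional groups, and announce a loop group version. Li–Nadler–Yun [LNY] ask for a geometric description of the affine cocenter, in the Betti setting.

The use of an averaging estimate comes from [MV]. The extra variable, and the form of the estimate that we use, are due to Tamarkin [Ta]. Lowering the depth by moving a point in the building is the method of Moy–Prasad [MP], made categorical by Yang [Ya]. Its iteration along Yu's subgroups [Yu] follows the exhaustion arguments of [KM], [Ki] and [Fi]. A categorical form of Yu's theory has been announced by Dhillon, Varshavsky and Yang; we do not use it. The transform of §3.2 is modelled on Howe's orbit method [Ho].

### 0.4. Organization of the article

Section 1 contains the microlocal estimates, and Section 2 the geometry of Yu subgroups. Section 3 proves the generation theorem. Section 4 applies it to $[\mathcal LG/\mathcal LG]$. The appendix shows that polar subsets are closed.

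## 1. Microsupports on ind-schemes

### 1.1. Constructible complexes

**1.1.1. Notation.** Let $\bar F$ be the field of Puiseux series, with valuation $v$. Let $\langle a,b\rangle$ be the constant term of $\operatorname{tr}(ab)$ in a faithful representation of $G$. This pairing identifies $\mathfrak g$ with its continuous $\mathbb C$-dual. For $x$ in the extended building $\mathcal B(G)$, we write $\mathfrak g_{x,a}\supset\mathfrak g_{x,a+}$ and $G_{x,a}\supset G_{x,a+}$ for the Moy–Prasad filtrations.

A variety is a separated $\mathbb C$-scheme of finite type, and points are $\mathbb C$-points. Sheaves have coefficients in $\Lambda=\overline{\mathbb Q}_\ell$. The symbol $\approx$ denotes an isomorphism up to shift.

**1.1.2. Singular support.** On a smooth variety, $SS(K)$ is the microsupport of the analytification of $K$. On an arbitrary variety $Y$, choose locally a closed embedding $i$ into a smooth variety. Then $SS(i_*K)_y$ is the preimage of a subset $SS(K)_y$ of the Zariski cotangent space $T_y^*Y$, and this subset is independent of $i$ [AGKRRV, E.6].

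For $X=\varinjlim Y$ of ind-finite type, put $\mathcal D_c(X)=\varinjlim D^b_c(Y)$. We define $SS(K)_y$ by taking the preimage in $T^*_yX=\varprojlim T^*_yY$.

We use the following standard facts [KS].

- Singular support commutes with smooth pullback, and $SS(K\boxtimes K')\subset SS(K)\times SS(K')$.
- $SS(K)$ is the union of the singular supports of the simple perverse constituents of $K$. For $K$ perverse, it is the support of the characteristic cycle.
- On $S\times Y$ with $S$ smooth, the cohomology sheaves of $K$ are locally constant along $S$ if and only if every covector in $SS(K)$ has zero $S$-component.

**1.1.3. Moment maps.** An *$\mathcal LG$-space* is a separated ind-scheme $X$ of ind-finite type with an action of $\mathcal LG$. Given a parahoric subgroup, every closed subvariety of $X$ lies in a stable one, on which the parahoric acts through a finite-dimensional quotient. If $S$ is a variety, then $S\times X$ is an $\mathcal LG$-space, with trivial action on $S$.

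The group $\tilde G=\mathcal LG\times\mathbb G_a$ acts on $\tilde X=X\times\mathbb A^1$. We denote the moment map by $(\mu,\tau):T^*\tilde X\to\mathfrak g\times\mathbb C$.

### 1.2. Exponential sheaves

Let $p:\tilde X\to X$ be the projection. Call $K\in\mathcal D_c(\tilde X)$ *null* if it is a pullback from $X$. Following [Ta] and [KoS], put
$$\Pi K=\operatorname{fib}(K\to p^!p_!K).$$
By base change, $K$ is null if and only if $\Pi K=0$, if and only if $K$ is constant on each fibre of $p$, if and only if $\tau=0$ on $SS(K)$.

**Definition 1.2.1.** The category $\mathcal E_c(X)$ of *exponential sheaves* consists of the $K\in\mathcal D_c(\tilde X)$ with $p_!K=0$. For any $K\in\mathcal D_c(\tilde X)$, put
$$MS(K)=\{\mu(\zeta)/\tau(\zeta):\ \zeta\in SS(K),\ \tau(\zeta)\neq0\}\subset\mathfrak g.$$
For $Z\subset\mathfrak g$, the subcategory $\mathcal E_{c,Z}(X)\subset\mathcal E_c(X)$ is defined by $MS(K)\subset Z$. For a cone $Z$, the subcategory $\mathcal D_{c,Z}(X)\subset\mathcal D_c(X)$ is defined by $\mu(SS(K))\subset Z$.

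The category $\mathcal E_c(X)$ is the left orthogonal of the null complexes. An exponential sheaf with $MS(K)=\emptyset$ is therefore zero. For $K\in\mathcal D_c(X)$, the exponential sheaf $\iota K=\Pi(K\boxtimes\delta_0)$ satisfies
$$MS(\iota K)=\mu(SS(K)),\qquad (\iota K)|_{X\times\{1\}}\approx K.\tag{1}$$

A complex is *monodromic* for the action of a torus $T$ if its cohomology sheaves are locally constant on the orbits. By 1.1.2, this means that the moment map $\mu_T$ vanishes on its singular support.

**Lemma 1.2.2.** *Let a complex torus $T$ act on a variety $Y$, and let $K\in\mathcal E_c(Y)$. If $\mu_T$ vanishes on $SS(K)\cap\{\tau\ne0\}$, then $K$ is monodromic.*

*Proof.* Pull back by the action map and embed $Y$ locally in a smooth variety. We may then assume that $K\in\mathcal E_c(T\times Y)$ with $Y$ smooth, and that $SS(K)\subset\{\sigma=0\}\cup\{\tau=0\}$, where $\sigma$ is the $T$-component. We must show that $SS(K)\subset\{\sigma=0\}$.

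The complex $K=\Pi K$ is an iterated extension of shifts of the $\Pi P$, for $P$ a non-null simple constituent of $K$. The complex $p_!P$ lies in perverse degrees $[0,1]$. Its degree $1$ part vanishes, since otherwise adjunction would embed $P$ in a null perverse sheaf. Hence $\Pi P$ is perverse, and we may assume that $K$ is perverse.

The characteristic cycle of $K$ is the sum of a cycle pulled back from $Y\times\mathbb A^1$ and a cycle pulled back from $T\times Y$. So the stalkwise Euler characteristic of $K$ has the form $f_1(y,z)+f_2(u,y)$, for $(u,y,z)\in T\times Y\times\mathbb A^1$. Integrating in $z$ and using $p_!K=0$ shows that $f_2$ is independent of $u$. The characteristic cycle is therefore contained in $\{\sigma=0\}$. ∎

### 1.3. Functoriality

**Definition 1.3.1.** A $G(F)$-invariant subset $Z\subset\mathfrak g$ is *admissible* if every lattice $\mathfrak a$ contains a lattice $\mathfrak b$ such that $Z\cap\mathfrak a$ is the preimage of a Zariski closed subset of $\mathfrak a/\mathfrak b$.

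Let $S$ be a variety and $q:S\times\tilde X\to\tilde X$ the projection. A morphism $\gamma:S\to\tilde G$ defines an automorphism $m_\gamma(u,y)=(u,\gamma(u)y)$ of $S\times\tilde X$. Put
$$\textstyle\int_\gamma K=q_!\,m_{\gamma!}K.$$
This functor preserves exponential sheaves. For $\gamma:S\to\mathcal LG$, we use the same notation for ordinary complexes.

**Proposition 1.3.2.** *If $Z$ is admissible, then $m_{\gamma!}$, $q_!$ and $q_*$ preserve the condition $MS\subset Z$.*

*Proof.* For $m_\gamma$, this follows from the equivariance of the moment map.

For $q$, use a finite affine cover of $S$ and closed embeddings to reduce to $S=\mathbb A^d$. Let $K$ be supported on $S\times Y\times\mathbb A^1$, with $Y\subset X$ a closed subvariety. A deep congruence subgroup acts trivially on $Y$. Hence there is a lattice $\mathfrak a$ containing $\mu(T_y^*X)$ for all $y\in Y$. Choose $\mathfrak b$ and a closed set $\bar Z\subset\mathfrak a/\mathfrak b$ as in 1.3.1. Choose a complement $V$ of $\mathfrak a^\perp$ in $\mathfrak b^\perp$, so that $V^*=\mathfrak a/\mathfrak b$.

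The infinitesimal action $V\times Y\times\operatorname{Spec}\mathbb C[\epsilon]/(\epsilon^2)\to X$ factors through a closed subscheme $Y'\supset Y$ of finite type. Locally, embed $Y'$ in a smooth variety $Y^\sharp$. We obtain a map of vector bundles $V\otimes\mathcal O_Y\to TY^\sharp|_Y$, and hence a morphism
$$\mu^\sharp:T^*Y^\sharp|_Y\to\mathfrak a/\mathfrak b.$$
At $y\in Y$, the maps $\mu^\sharp$ and $\mu\bmod\mathfrak b$ come from the same map on $T_y^*Y'$, which is a quotient of both $T_y^*Y^\sharp$ and $T_y^*X$. So for complexes supported over $Y$, the condition $MS\subset Z$ says that the singular support projects into
$$C=\{\tau=0\}\cup\{\tau\neq0,\ \mu^\sharp/\tau\in\bar Z\}\subset T^*(Y^\sharp\times\mathbb A^1).$$
This set is closed.

By Tamarkin's estimate [GS, Thm. 1.16], for a projection $q$ along a vector space, $SS(q_!K)$ and $SS(q_*K)$ lie in the closure of the projection of $SS(K)$. They therefore lie in $C$. ∎

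**Remark 1.3.3.** One cannot restrict covectors to a compact subgroup before taking closures. In $\mathfrak{sl}_2(F)$, the nilpotent elements $t^{-1}h+\epsilon t^{-2}e-\epsilon^{-1}f$ converge to $t^{-1}h$ as linear forms on $t\,\mathfrak{sl}_2[[t]]$. This is why the proof retains directions transverse to $Y$.

**1.3.4. Averaging.** A *pair* $(H,\psi)$ consists of a closed subgroup $H$ with $G_{x,n}\subset H\subset G_{x,0+}$ for some $x$ and $n$, and an element $\psi\in\mathfrak g$ vanishing on $[\mathfrak h,\mathfrak h]$. The element $\psi$ integrates to a character $H\to\mathbb G_a$.

A complex is *$(H,\psi)$-equivariant* if it is equivariant for the subgroup $\{(h,-\psi(h))\}\subset\tilde G$. Its singular support then annihilates the orbits, so
$$MS(K)\subset\psi+\mathfrak h^\perp.\tag{2}$$
The inclusion of equivariant complexes has adjoints $\operatorname{Av}_!\approx q_!m_{\gamma!}q^*$ and $\operatorname{Av}_*=q_*m_{\gamma!}q^*$. Here $S$ is a sufficiently large finite-dimensional quotient of the subgroup, and $\gamma$ is a section. For admissible $Z$, both adjoints preserve the condition $MS\subset Z$, and $\operatorname{Av}_!$ preserves $\mathcal E_{c,Z}$.

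## 2. Polar subsets and Yu subgroups

### 2.1. Polar subsets

**2.1.1. Expansions.** Let $\xi\in\mathfrak g$, and let $T$ be a maximal torus whose Lie algebra contains $\xi_{ss}$. Put $\mathfrak t_{\mathbb C}=X_*(T_{\bar F})\otimes\mathbb C$. There is a unique expansion
$$\xi_{ss}=\sum_d\xi_d,\qquad \xi_d\in t^{-d}\mathfrak t_{\mathbb C}.$$
It is independent of $T$ and commutes with conjugation and with the Galois action. In particular $\xi_d\in\mathfrak g$. Put $\xi^s=\sum_{d>s}\xi_d$.

Fix $\lambda\in\mathfrak g$ with $\lambda=\lambda^0$. Writing $\sim$ for conjugacy under $G(\bar F)$, put
$$Z_{\lambda,r}=\{\xi:\xi^r\sim\lambda^r\},\qquad Z_\lambda=\{\xi\in Z_{\lambda,0}:\xi_0=0\}.$$
These sets are admissible by Proposition 5.1.1. For $\lambda=0$ they are $\mathfrak g_{\ge-r}$ and $\mathcal N$.

**2.1.2. Buildings.** We recall some standard facts; see [KP] and [Yu, §§1–2]. Buildings and filtrations satisfy Galois descent along finite extensions of $F$. If $L\subset G$ is a twisted Levi subgroup, then $\mathcal B(L)$ is the set of points of $\mathcal B(G)$ that lie, over some extension, in the apartment of a maximal torus of $L$. For such a point, $\mathfrak l_{x,a}=\mathfrak l\cap\mathfrak g_{x,a}$. We use the same notation for other subspaces of $\mathfrak g$.

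Over a splitting field and in Chevalley coordinates, $\mathfrak l_{x,a}$ is given by $v(\xi_\alpha)+\alpha(x)\ge a$, for $\alpha$ a root or $0$. This has the following consequences.

**(B1)** We have $\mathfrak g_{x,a}^\perp=\mathfrak g_{x,(-a)+}$. For $(y,b)$ near $(x,a)$, we have $\mathfrak g_{x,a+}\subset\mathfrak g_{y,b+}\subset\mathfrak g_{y,b}\subset\mathfrak g_{x,a}$.

**(B2)** The function $x\mapsto\sup\{a:\xi\in\mathfrak g_{x,a}\}$ is concave on segments.

**(B3)** If $\eta\in\mathfrak l_{x,-s}$, then $\eta^s=0$, and the $L(\bar F)$-class of $\eta_s$ depends only on $\eta$ modulo $\mathfrak l_{x,(-s)+}$. Indeed, invariant polynomials are sums of monomials of weight zero.

### 2.2. Yu subgroups

For $s\ge0$, let $M^s$ be the centralizer of $\lambda^s$. For $s>0$, put $M^{s-}=M^{s-\epsilon}$ with $\epsilon$ small. Let $\mathfrak g^d$ be the orthogonal complement of $\mathfrak m^{d-}$ in $\mathfrak m^d$. Geometrically, it is the sum of the root spaces with $v(\alpha(\lambda))=-d$. We have
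$$[\mathfrak m^{d-},\mathfrak g^d]\subset\mathfrak g^d,\qquad[\mathfrak g^d,\mathfrak g^d]\subset\mathfrak m^d.\tag{3}$$

Fix $s\ge0$, put $L=M^s$, and let $x\in\mathcal B(L)$. The orthogonal decomposition $\mathfrak g=\mathfrak l\oplus\bigoplus_{d>s}\mathfrak g^d$ is compatible with the filtration at $x$. For $d>s$, the map $\operatorname{ad}\lambda^s:\mathfrak g^d_{x,a}\to\mathfrak g^d_{x,a-d}$ is bijective. Put
$$\mathfrak u_x=\bigoplus_{d>s}\mathfrak g^d_{x,(d/2)+},\qquad \mathfrak u'_x=\bigoplus_{d>s}\mathfrak g^d_{x,d/2},$$
$$\mathfrak h_{x,s}=\mathfrak l_{x,s+}\oplus\mathfrak u_x,\qquad\mathfrak q=\mathfrak l_{x,s+}\oplus\mathfrak u'_x.$$

By (3), $[\mathfrak q,\mathfrak q]\subset\mathfrak h_{x,s}$. The form $\Omega(a,b)=\langle\lambda^s,[a,b]\rangle$ has kernel $\mathfrak l$. Inside $\bigoplus_{d>s}\mathfrak g^d$, the lattices $\mathfrak u_x$ and $\mathfrak u_x'$ are each other's $\Omega$-orthogonals. So $\Omega$ induces a symplectic form on
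$$\mathsf W=\mathfrak q/\mathfrak h_{x,s}=\mathfrak u'_x/\mathfrak u_x,$$
and $(H_{x,s},\lambda^s)$ is a pair, where $H_{x,s}=\exp\mathfrak h_{x,s}$. The group $L_{x,0}/L_{x,0+}$ acts on $\mathsf W$ and preserves $\Omega$.

Put $A_{x,s}=\lambda^s+\mathfrak h_{x,s}^\perp$. Define $w:A_{x,s}\to\mathsf W$ and $\rho:A_{x,s}\to\mathfrak l_{x,-s}/\mathfrak l_{x,0+}$ by
$$\langle\xi-\lambda^s,b\rangle=\Omega(b,w(\xi))\qquad(b\in\mathfrak q),$$
$$\langle\rho(\xi),c\rangle=\langle\xi-\lambda^s,c\rangle+\tfrac12\Omega\big(w(\xi),[c,w(\xi)]\big)\qquad(c\in\mathfrak l_{x,0}).$$
Both maps are $L_{x,0}$-equivariant. The quadratic term vanishes for $c\in\mathfrak l_{x,0+}$. We write $e^a\xi$ for $\operatorname{Ad}(\exp a)\xi$.

**Lemma 2.2.1.**

(i) *For $a\in\mathfrak q$ and $\xi\in A_{x,s}$, we have $e^a\xi\in A_{x,s}$, $w(e^a\xi)=w(\xi)+a$ and $\rho(e^a\xi)=\rho(\xi)$.*

(ii) *Every $\xi\in A_{x,s}$ is conjugate under $\exp\mathfrak q$ to some $\lambda^s+\eta$, where $\eta\in\mathfrak l_{x,-s}$ lifts $\rho(\xi)$.*

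(iii) *Let $y\in\mathcal B(L)$ be near $x$. Let $\mathfrak a$ be a subspace with $\mathfrak l_{x,s+}\subset\mathfrak a\subset\mathfrak l_{y,0+}$, and let $\eta\in\mathfrak l_{x,-s}$. Then*
$$\lambda^s+\eta+(\mathfrak a\oplus\mathfrak u_y)^\perp=\{\xi\in A_{x,s}:\ w(\xi)\in\mathfrak u'_y/\mathfrak u_x,\ \ \rho(\xi)|_{\mathfrak a}=\eta|_{\mathfrak a}\}.$$

*Proof.* (i) The form $\xi$ agrees with $\lambda^s$ on $[\mathfrak q,\mathfrak q]$ and kills $[\mathfrak q,\mathfrak h_{x,s}]$. Expanding $e^{-\operatorname{ad}a}$ therefore gives, for $b\in\mathfrak q$ and $c\in\mathfrak l_{x,0}$,
$$\langle e^a\xi-\xi,b\rangle=\Omega(b,a),\qquad\langle e^a\xi-\xi,c\rangle=\Omega([c,a],w(\xi))-\tfrac12\Omega(a,[c,a]).$$
The first formula proves the first two claims. The second expression cancels the change in the quadratic term of $\rho$.

(ii) For $k\ge0$, put $\mathfrak v_k=\mathfrak l_{x,-s}\oplus\bigoplus_{d>s}\mathfrak g^d_{x,k-d/2}$, so that $A_{x,s}=\lambda^s+\mathfrak v_0$. For $a\in\bigoplus_{d>s}\mathfrak g^d_{x,k+d/2}$, relation (3) and the inequality $d>s$ give $[a,\mathfrak v_k]\subset\mathfrak v_{k+}$.

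Given $\xi\in\lambda^s+\mathfrak v_k$, choose such an $a$ for which $[a,\lambda^s]$ cancels the components of $\xi$ in the $\mathfrak g^d$. Then $e^a\xi\in\lambda^s+\mathfrak v_{k+}$. The jumps of the filtration are discrete, so the iteration converges. By (i), $\rho$ is unchanged.

(iii) By (B1), $\mathfrak u_x\subset\mathfrak u_y\subset\mathfrak u'_y\subset\mathfrak u'_x$, so both sides lie in $A_{x,s}$. The form $\xi-\lambda^s$ kills $\mathfrak u_y$ if and only if $w(\xi)\in\mathfrak u'_y/\mathfrak u_x$. In that case the quadratic term vanishes on $\mathfrak a$, because $[\mathfrak a,\mathfrak u'_y]\subset\mathfrak u_y$. ∎

**Definition 2.2.2.** Take $s=0$ and put $M=M^0$. A point $x\in\mathcal B(M)$ is *generic* if $M_{x,0}/M_{x,0+}$ is a torus acting trivially on $\mathsf W$. In the apartment of a maximal split torus of $M$, this holds outside a locally finite union of hyperplanes.

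Let $T_x$ be the group of constant loops in that split torus. It maps isomorphically onto $M_{x,0}/M_{x,0+}$. The *Yu subgroup* is $J=T_x\ltimes H_{x,0}$. A complex is *$(J,\lambda)$-monodromic* if it is $(H_{x,0},\lambda)$-equivariant and $T_x$-monodromic.

**Proposition 2.2.3.**

(i) *We have $A_{x,s}\subset Z_{\lambda,s}$.*

(ii) *Let $s>r$ and $\xi\in A_{x,s}\cap Z_{\lambda,r}$, and let $\eta$ be as in 2.2.1(ii). Then $\eta_s$ is $L(\bar F)$-conjugate to $\lambda_s$.*

(iii) *If $x$ is generic, then $\xi\in A_{x,0}$ lies in $Z_\lambda$ if and only if it kills $\operatorname{Lie}T_x$.*

*Proof.* By 2.2.1(ii) and (B3), $\xi$ is conjugate to an element $\xi'=\lambda^s+\eta$ with $(\xi')^s=\lambda^s$ and $\xi'_s=\eta_s$. This proves (i).

An element conjugating $(\xi')^r$ to $\lambda^r$ fixes $\lambda^s$. So it lies in $L(\bar F)$, and it sends $\eta_s$ to $\lambda_s$. This proves (ii).

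In (iii), identify $\rho(\xi)$ with an element of $\operatorname{Lie}T_x$. By (B3), this element is conjugate to $\eta_0$. So $\xi\in Z_\lambda$ if and only if $\rho(\xi)=0$. The quadratic term of $\rho$ vanishes because $x$ is generic. Finally, $\lambda$ kills $\operatorname{Lie}T_x$ because it has no constant term. ∎

### 2.3. Leading terms

**Lemma 2.3.1.** *Let $s>0$ be rational, and put $L=M^s$ and $L'=M^{s-}$. Let $x\in\mathcal B(L)$ be rational, and put $\mathsf V=\mathfrak l_{x,-s}/\mathfrak l_{x,(-s)+}$.*

(i) *The elements $\eta\in\mathfrak l_{x,-s}$ for which $\eta_s$ is $L(\bar F)$-conjugate to $\lambda_s$ form the preimage of a closed subset $\Sigma\subset\mathsf V$. It is a finite union of $L_{x,0}$-orbits.*

(ii) *Let $\eta$ be such an element. After conjugating $(x,\eta)$ by $L(F)$, we have $x\in\mathcal B(L')$, and there are points $y\in\mathcal B(L')$ arbitrarily near $x$ with $\eta\in\lambda_s+\mathfrak l_{y,(-s)+}$.*

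*Proof.* (i) Choose a finite extension $E$ that contains $t^s$, splits $L$, and makes $x$ hyperspecial. The parahoric at $x$ over $E$ is then $L_{\mathbb C}(\mathcal O_E)$, for a complex reductive group $L_{\mathbb C}$. A generator of $\operatorname{Gal}(E/F)$ induces an automorphism $\theta$ of $L_{\mathbb C}$ of finite order.

Reduction of $t^s\eta$ identifies $\mathsf V$ with an eigenspace of $\theta$ in $\mathfrak l_{\mathbb C}$. The group $L_{x,0}$ acts through its quotient $(L_{\mathbb C}^\theta)^\circ$. The set $\Sigma$ is the intersection of this eigenspace with one fibre of $\mathfrak l_{\mathbb C}\to\mathfrak l_{\mathbb C}/\!/L_{\mathbb C}$. That fibre has finitely many $L_{\mathbb C}$-orbits. By Vinberg [Vi], each of them meets an eigenspace in finitely many $(L_{\mathbb C}^\theta)^\circ$-orbits.

(ii) Let $h\in\mathfrak l_{\mathbb C}$ be the semisimple part of the reduction of $t^s\eta$. By successive approximation, $t^s\eta$ is $L_{\mathbb C}(\mathcal O_E)$-conjugate to $h+n$, where $n$ commutes with $h$ and has nilpotent reduction. The same element conjugates $\eta_s$ to $t^{-s}h$. Since $x$ lies in the apartment of every maximal torus of $L_{\mathbb C}$, it lies in the building of the centralizer of $\eta_s$ in $L$.

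By Steinberg's theorem [St], $H^1(F,L')=1$. So after conjugating by $L(F)$, we have $\eta_s=\lambda_s$ and $x\in\mathcal B(L')$. Then $\eta'=\eta-\lambda_s$ lies in $\mathfrak l'_{x,-s}$, and its eigenvalues have valuation $>-s$.

For every $z$ in the building of the centralizer of $\eta'_{ss}$ in $L'$, we have $\eta'_{ss}\in\mathfrak l'_{z,(-s)+}$. Translate $z$ by a cocharacter of this centralizer that contracts the nilpotent part of $\eta'$. We obtain $z$ with $\eta'\in\mathfrak l'_{z,(-s)+}$. By (B2), every point of the segment $(x,z]$ works. If $z=x$, take $y=x$. ∎

## 3. The generation theorem

### 3.1. Statement

**3.1.1.** We treat two cases together.

(a) Let $r\ge0$ be rational and put $Z=Z_{\lambda,r}$. A complex is *standard* if it is $(H_{x,r},\lambda^r)$-equivariant for some $x\in\mathcal B(M^r)$.

(b) Put $r=0$ and $Z=Z_\lambda$, and fix a Yu subgroup $J$. A complex is *standard* if it is $(J,\lambda)$-monodromic.

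By (2), 2.2.3 and 1.2.2, an exponential sheaf is standard if and only if it is equivariant for the relevant pair and satisfies $MS\subset Z$. When $\lambda=0$, the definitions also apply to ordinary complexes.

**Theorem 3.1.2.** *Let $X$ be an $\mathcal LG$-space. Then $\mathcal E_{c,Z}(X)$ is the thick subcategory generated by the objects $\int_\gamma K$, where $\gamma:S\to\mathcal LG$ is a morphism from a variety and $K\in\mathcal E_c(S\times X)$ is standard. If $\lambda=0$, the same holds with $\mathcal D$ in place of $\mathcal E$.*

Let $\mathcal T\subset\mathcal E_c(X)$ be this thick subcategory. Proposition 1.3.2 gives $\mathcal T\subset\mathcal E_{c,Z}(X)$. To prove the opposite inclusion, we turn it into a statement about subsets of $\mathfrak g$.

### 3.2. A Kirillov transform

Fix a parahoric $P=G_{x,0}$ and an integer $n>0$, and put $P_n=P/G_{x,n}$. We identify subsets of $\mathfrak p_n^*=\mathfrak g_{x,(-n)+}/\mathfrak g_{x,0+}$ with their preimages in $\mathfrak g$.

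A constructible complex on $P_n\times\mathbb G_a$ acts on $\mathcal E_c(S\times X)$ by $!$-convolution. To define this action, first pull the complex back to $P_{n'}\times\mathbb G_a$ for large $n'$; the result is well defined up to shift. Null complexes act by zero.

Let $\mathfrak p_n^{\rm nil}$ be the variety of nilpotent elements of $\mathfrak p_n$. Consider
$$\varepsilon:\mathfrak p_n^*\times\mathfrak p_n^{\rm nil}\to P_n\times\mathbb G_a,\qquad(\xi,a)\mapsto(\exp a,-\langle\xi,a\rangle).$$
For $\mathcal F\in D^b_c(\mathfrak p_n^*)$, put $\operatorname{Kir}(\mathcal F)=\varepsilon_!(\mathcal F\boxtimes\Lambda)$.

**Definition 3.2.1.** The complex $\mathcal F$ is *good* if
$$\textstyle\int_\gamma\big(\operatorname{Kir}(\mathcal F)*K\big)\in\mathcal T$$
for all $\gamma:S\to\mathcal LG$ and all $K\in\mathcal E_{c,Z}(S\times X)$. A locally closed set $A$ is *good* if the extension by zero $\Lambda_A$ is good.

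Good complexes form a thick subcategory. In particular, a set with a finite stratification by good sets is good.

**Lemma 3.2.2.** *Let $\mathfrak h\subset\mathfrak p_n^{\rm nil}$ be a linear subspace. Let $U\subset\mathfrak h^*$ be locally closed, with preimage $A\subset\mathfrak p_n^*$. Then, modulo null complexes, $\operatorname{Kir}(\Lambda_A)\approx\varepsilon_!\Lambda_{U\times\mathfrak h}$.*

*Proof.* Split $\mathfrak p_n^{\rm nil}$ into $\mathfrak h$ and its complement. The first part gives the stated term, since $A\to U$ is an affine bundle. Now fix $a\notin\mathfrak h$. Translations of $A$ by $\mathfrak h^\perp$ induce all translations of $\mathbb G_a$. So the direct image is constant on $\{\exp a\}\times\mathbb G_a$. ∎

For a pair $(H,\psi)$ with $G_{x,n}\subset H\subset P$, the lemma gives $\operatorname{Kir}(\Lambda_{\psi+\mathfrak h^\perp})*K\approx\operatorname{Av}_!K$. We obtain the following criterion.

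**Corollary 3.2.3.** *The affine space $\psi+\mathfrak h^\perp$ of a pair is good if and only if $\int_\gamma K\in\mathcal T$ for all $\gamma$ and all $(H,\psi)$-equivariant $K\in\mathcal E_{c,Z}(S\times X)$.*

For affine spaces of pairs, goodness is therefore independent of $P$ and $n$, and invariant under $G(F)$. It also passes to any smaller affine space of a pair, since equivariance for a larger group is a stronger condition.

**Lemma 3.2.4.** *Let $A$ be good.*

(i) *Let $\delta:S'\to P_n$ be a morphism from a variety, and let $f:S'\times A\to\mathfrak p_n^*$ be the action map. Then $f_!\Lambda$ is good.*

(ii) *Let $R_1\subset R\subset P_n$ be closed subgroups, with $R_1$ stabilizing $A$. Then the $!$-direct image of $\Lambda$ from $R\times^{R_1}A$ is good.*

*Proof.* (i) The map $P\to P_n$ has a section, so we may lift $\delta$ to $P$. Since $\varepsilon$ is equivariant, $\operatorname{Kir}(f_!\Lambda)$ is the $!$-direct image of $\Lambda_{S'}\boxtimes\operatorname{Kir}(\Lambda_A)$ under conjugation by $\delta$. Hence
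$$\textstyle\int_\gamma\big(\operatorname{Kir}(f_!\Lambda)*K\big)\approx\int_{\gamma\delta}\big(\operatorname{Kir}(\Lambda_A)*m_\delta^*(\Lambda_{S'}\boxtimes K)\big).$$
By 1.3.2, $m_\delta^*(\Lambda_{S'}\boxtimes K)$ lies in $\mathcal E_{c,Z}(S'\times S\times X)$. So the right side lies in $\mathcal T$.

(ii) Stratify $R/R_1$ so that each stratum has a finite étale cover $S'$ that lifts to $R$. The contribution of that stratum is a direct summand of the direct image from $S'\times A$. Apply (i). ∎

### 3.3. Microlocal vanishing

**Proposition 3.3.1.** *Let $G_{x,n}\subset H\subset G_{x,0+}$ be a closed subgroup. Let $U$ be a locally closed set of characters of $\mathfrak h/\mathfrak g_{x,n}$, with preimage $A\subset\mathfrak g$. If $A\cap Z=\emptyset$, then $A$ is good.*

*Proof.* Let $K\in\mathcal E_{c,Z}(S\times X)$. Let $H$ act on $U\times S\times\tilde X$, the action over $\psi\in U$ being that of $(h,-\psi(h))\in\tilde G$. Let $K'$ be the $!$-average of $\Lambda_U\boxtimes K$ for this action. It is an exponential sheaf. By 3.2.2, $\operatorname{Kir}(\Lambda_A)*K$ is, up to shift, its $!$-direct image along $U$.

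By 1.3.2, $MS(K')\subset Z$. Since $K'$ is equivariant, its singular support annihilates the orbits, so $MS(K')\subset A$. Thus $MS(K')=\emptyset$ and $K'=0$. ∎

### 3.4. Proof of Theorem 3.1.2

We show that $A_{x,s}$ is good for all $s\ge r$ and all $x\in\mathcal B(M^s)$. Each computation takes place in one group $P_n$, with $n$ large. We change parahorics only through 3.2.3.

**Step 1: Heisenberg exchange.** *In the situation of 2.2.1(iii), if $\lambda^s+\eta+(\mathfrak a\oplus\mathfrak u_y)^\perp$ is good, then so is*
$$\{\xi\in A_{x,s}:\rho(\xi)|_{\mathfrak a}=\eta|_{\mathfrak a}\}.$$

Take $P=G_{x,0}$, and let $S'$ be a linear complement of $\mathfrak u'_y$ in $\mathfrak u'_x$. By 2.2.1(i) and (iii), the map $(a,\xi)\mapsto e^a\xi$ is an isomorphism from the product of $S'$ and the first set onto the second set. Apply 3.2.4(i).

**Step 2: The case $s=r$.** In case (a), every $A_{x,r}$ is good by 3.2.3. In case (b), 3.1.1 and 3.2.3 show this at the chosen generic point. Since $\mathcal B(M)$ is connected, it suffices to prove the following for $y$ near an arbitrary point $x$: $A_{x,0}$ is good if and only if $A_{y,0}$ is good.

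One direction follows from $A_{y,0}\subset A_{x,0}$. Conversely, suppose that $A_{y,0}$ is good. Let $\bar{\mathfrak p}=\mathfrak m_{y,0}/\mathfrak m_{x,0+}$, a parabolic subalgebra of $\mathfrak m_{x,0}/\mathfrak m_{x,0+}$. Step 1, with $\mathfrak a=\mathfrak m_{y,0+}$ and $\eta=0$, shows that $\rho^{-1}(\bar{\mathfrak p})$ is good. The map
$$M_{x,0}\times^{M_{y,0}}\rho^{-1}(\bar{\mathfrak p})\to A_{x,0}$$
is the base change along $\rho$ of a partial Grothendieck–Springer map. The latter is proper, surjective and generically finite between smooth varieties. So $\Lambda$ is a summand of the direct image of $\Lambda$, and 3.2.4(ii) applies.

**Step 3: Root exchange.** *Let $s>0$, $L=M^s$, $L'=M^{s-}$ and $y\in\mathcal B(L')$. Let $s'<s$ be sufficiently close to $s$. If $A_{y,s'}$ is good, then so is*
$$\lambda^s+\lambda_s+(\mathfrak l_{y,s}\oplus\mathfrak u_y)^\perp,$$
*where $\mathfrak u_y$ is formed with the indices $d>s$.*

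Take $P=G_{y,0}$. For $s/2\le c<s$, put
$$\mathfrak c_c=\mathfrak l'_{y,(-s)+}\oplus\mathfrak g^s_{y,-c}\oplus\bigoplus_{d>s}\mathfrak g^d_{y,-d/2},\qquad C_c=\lambda^s+\lambda_s+\mathfrak c_c.$$
Then $C_{s/2}=A_{y,s'}$, and for $c$ near $s$ the set $C_c$ is the one in the claim. It is the affine space of a pair. There are finitely many jumps in between, so it suffices to pass from $C_{c-\epsilon}$ to $C_c$.

For $a\in\mathfrak g^s_{y,s-c}$, relation (3) gives $[a,\mathfrak c_c]\subset\mathfrak c_{c-\epsilon}$. So $e^a$ preserves $C_c$ and acts on $C_c/\mathfrak c_{c-\epsilon}$ as translation by $[a,\lambda_s]$. Let $S'$ be a complement of $\mathfrak g^s_{y,(s-c)+}$ in $\mathfrak g^s_{y,s-c}$. The map $a\mapsto[a,\lambda_s]$ identifies $S'$ with $\mathfrak c_c/\mathfrak c_{c-\epsilon}$. Hence $S'\times C_{c-\epsilon}\to C_c$ is an isomorphism, and 3.2.4(i) applies.

**Step 4: A minimal counterexample.** Suppose that some $A_{x,s}$ is not good. The half-line $[r,\infty)$ is a finite union of intervals $[r',r'')$, with $r'$ rational, on which $\lambda^s$ is constant. Take the first one containing a counterexample, and let $L$ be the corresponding group. Choose a compact rational polytope $C$, in an apartment of $L$, that meets every $L(F)$-orbit. Choose a rational $s_1<r''$ such that $C\times[r',s_1]$ contains a counterexample.

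On this set, $\mathfrak h_{x,s}$ takes finitely many values, each on a subset defined by rational linear inequalities. Goodness is an open condition, by (B1) and 3.2.3. So the counterexamples form a finite union of compact rational polytopes. There is therefore a counterexample $(x,s)$ with $s$ minimal and with $x$ and $s$ rational. By Step 2, $s>r$.

**Step 5: Lowering the depth.** Keep this $(x,s)$, and use the notation of 2.3.1. Put $\mathfrak h'=\mathfrak l_{x,s}\oplus\mathfrak u_x$. Since $s>0$, we have $[\mathfrak h',\mathfrak h']\subset\mathfrak h_{x,s}$. Also $\Omega$ vanishes on $\mathfrak h'$. So every element of $A_{x,s}$ is a character of $\mathfrak h'$. The projection
$$\pi:A_{x,s}\to A_{x,s}/\mathfrak h'^\perp\cong\mathsf V$$
is $\rho$ modulo $\mathfrak l_{x,(-s)+}$.

By 2.2.3(ii), the set $\pi^{-1}(\mathsf V\setminus\Sigma)$ does not meet $Z$. It is good by 3.3.1. The set $\Sigma$ is a finite union of $L_{x,0}$-orbits. By 3.2.4(ii), we reach a contradiction once we show that each fibre
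$$\pi^{-1}(\bar\eta)=\lambda^s+\eta+\mathfrak h'^\perp,\qquad\bar\eta\in\Sigma,$$
is good.

This fibre is the affine space of a pair, so we may conjugate it by $L(F)$. By 2.3.1(ii), we may assume that $x\in\mathcal B(L')$ and that $\eta\in\lambda_s+\mathfrak l_{y,(-s)+}$ for some $y\in\mathcal B(L')$ near $x$. By (B1), $\mathfrak l_{x,s+}\subset\mathfrak l_{y,s}\subset\mathfrak l_{x,s}$.

By minimality, $A_{y,s'}$ is good for $s'<s$ close to $s$. Apply Step 3, and then Step 1 to the subspace $\mathfrak a=\mathfrak l_{y,s}$ and the element $\lambda_s$. The quadratic term of $\rho$ vanishes on $\mathfrak a$, so we find that
$$\lambda^s+\lambda_s+(\mathfrak l_{y,s}\oplus\mathfrak u_x)^\perp$$
is good. This is the affine space of a pair, and it contains $\pi^{-1}(\bar\eta)$. So $\pi^{-1}(\bar\eta)$ is good, which is the desired contradiction.

**Step 6: Conclusion.** For large $s$, we have $\lambda^s=0$ and $H_{x,s}=G_{x,s+}$. Any $K\in\mathcal E_{c,Z}(X)$ is equivariant for this group once $s$ is large enough. Since $A_{x,s}$ is good, 3.2.3 gives $K\in\mathcal T$.

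Finally, let $\lambda=0$ and $K\in\mathcal D_{c,Z}(X)$. By (1), $\iota K\in\mathcal T$. Restriction to $X\times\{1\}$ commutes with $\int_\gamma$, preserves standard complexes, and recovers $K$. The opposite inclusion follows from (1) and 1.3.2. ∎

## 4. Microsupports for character sheaves

### 4.1. Sheaves on the adjoint quotient

Fix $o\in\mathcal B(G)$ and put $X_n=\mathcal LG/G_{o,n}$. It is an $\mathcal LG$-space under left translation. We have $\mathcal D_c(\mathcal LG)=\varinjlim_n\mathcal D_c(X_n)$, independently of $o$, and $\mathcal D(\mathcal LG)$ is its ind-completion. The same applies to $\tilde G$.

Smooth pullback does not change $MS$, so the categories $\mathcal E_{c,Z}(\mathcal LG)$ are defined. Let $\mathcal E_Z(\mathcal LG)\subset\mathcal D(\tilde G)$ be the closure of $\mathcal E_{c,Z}(\mathcal LG)$ under colimits. Let $u:\tilde G\to[\tilde G/\mathcal LG]$ be the quotient by conjugation.

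**Definition 4.1.1.** An object $\mathcal K\in\mathcal D([\tilde G/\mathcal LG])$ is an *exponential sheaf on $[\mathcal LG/\mathcal LG]$ with singular support in $Z$* if $u^!\mathcal K\in\mathcal E_Z(\mathcal LG)$. These objects form a category $\mathcal E_Z([\mathcal LG/\mathcal LG])$. For a cone $Z$, the category $\mathcal D_Z([\mathcal LG/\mathcal LG])$ is defined likewise.

**Remark 4.1.2.** For unbounded sheaves, [Bou] uses test pairs instead, and we make no claim about that definition. It allows formal schemes as test spaces, which has unwanted effects. For example, the neutral component of $\mathrm{Gr}_{\mathbb G_m}$ is formally smooth, has a single point, and is closed in $\mathrm{Gr}_{SL_2}$. It carries a function with nonzero differential, and that function is not locally acyclic, since its generic fibre is empty. So with that definition, the zero section is not a microsupport of the dualizing complex of the affine Grassmannian.

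For $\gamma:S\to\mathcal LG$, let $r_\gamma$ and $c_\gamma$ be right translation and conjugation by $\gamma$ on $S\times\tilde G$. Then $m_\gamma=c_\gamma r_\gamma$. At finite level, $r_\gamma$ is a smooth map $S\times\tilde X_{n'}\to S\times\tilde X_n$ that commutes with the left action. So it does not change $MS$. Therefore $r_\gamma$ and $c_\gamma$ both preserve $\mathcal E_{c,Z}$, for admissible $Z$.

**Lemma 4.1.3.** *The functor $u^!$ is continuous and conservative, and it has a left adjoint $\operatorname{ch}$. Moreover:*

(i) *For $K$ constructible on $S\times\tilde G$, we have $\operatorname{ch}(q_!c_{\gamma!}K)\cong\operatorname{ch}(q_!K)$.*

(ii) *For $Z$ admissible, $\operatorname{ch}$ sends $\mathcal E_{c,Z}(\mathcal LG)$ into $\mathcal E_Z([\mathcal LG/\mathcal LG])$.*

*Proof.* Continuity and conservativity follow from descent. Let $I$ be an Iwahori subgroup, and factor $u$ through $[\tilde G/I]$. For the first map, the left adjoint is $!$-averaging under $I$. On a constructible complex, it is computed using a finite-dimensional quotient of $I$. The second map is ind-fp-proper, so its $!$-pullback has a left adjoint satisfying base change [BKV, Prop. 5.3.7].

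For (i), we have $uqc_\gamma\cong uq$. Pass to the left adjoints of the $!$-pullbacks.

For (ii), let $K'$ be the pullback to $\tilde G$ of the $I$-average of $K$. It has the form $q_!c_{\gamma!}(\Lambda\boxtimes K)$ up to shift, so it lies in $\mathcal E_{c,Z}$. By base change, $u^!\operatorname{ch}(K)$ is the filtered colimit of the proper direct images of the twisted products $\omega_Y\tilde\boxtimes K'$. Here $Y$ runs over the finite unions of Schubert varieties in $\mathcal LG/I$.

Each Schubert cell lifts to a morphism $\gamma:S\to\mathcal LG$. So each of these direct images is a finite extension of objects $q_!c_{\gamma!}(\mathcal F\boxtimes K')$, with $\mathcal F$ constructible on a cell. These objects lie in $\mathcal E_{c,Z}$ by 1.3.2. ∎

### 4.2. The microlocal characterization

**Theorem 4.2.1.** *In either case of 3.1.1, $\mathcal E_Z([\mathcal LG/\mathcal LG])$ is generated by the compact objects $\operatorname{ch}(K)$, where $K\in\mathcal E_c(\mathcal LG)$ is standard for both left and right translation, with the same subgroup on both sides. If $\lambda=0$, the same holds with $\mathcal D$ in place of $\mathcal E$.*

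*Proof.* By 4.1.3, the objects $\operatorname{ch}(K)$ with $K\in\mathcal E_{c,Z}(\mathcal LG)$ are compact and lie in $\mathcal E_Z([\mathcal LG/\mathcal LG])$. They generate it. Indeed, if $\mathcal K$ lies in this category and is right orthogonal to them, then $u^!\mathcal K$ is right orthogonal to the generators of $\mathcal E_Z(\mathcal LG)$. So $u^!\mathcal K=0$, and $\mathcal K=0$.

By Theorem 3.1.2 for the spaces $X_n$, it remains to treat $\operatorname{ch}(\int_\gamma K)$, with $K$ standard on the left. Let $(H,\psi)$ be the corresponding pair. By 4.1.3(i),
$$\textstyle\operatorname{ch}\big(\int_\gamma K\big)\cong\operatorname{ch}(K_1),\qquad K_1=q_!r_{\gamma!}K.$$
The complex $K_1$ lies in $\mathcal E_{c,Z}$ and is $(H,\psi)$-equivariant on the left.

Let $K_2$ be its $!$-average under conjugation by $H$. Applying 4.1.3(i) with $S$ an affine space gives $\operatorname{ch}(K_2)\approx\operatorname{ch}(K_1)$. The complex $K_2$ lies in $\mathcal E_{c,Z}$. It is equivariant on the left and under conjugation, hence also on the right. This settles case (a).

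In case (b), $K_2$ is monodromic on the left by 3.1.1. Take a covector of $SS(K_2)$ with $\tau\ne0$ at a point over $g\in\mathcal LG$, and put $\xi=\mu/\tau$. The corresponding value for the right action is $\operatorname{Ad}(g^{-1})\xi$. It lies in $Z_\lambda$ by invariance, and in $A_{x,0}$ by right equivariance. By 2.2.3(iii), it kills $\operatorname{Lie}T_x$. Taking $o=x$ and applying 1.2.2 to the right action, we see that $K_2$ is monodromic on the right.

For ordinary sheaves, Lemma 4.1.3 and this proof apply with the factor $\mathbb G_a$ omitted. ∎

For $\lambda=0$, case (b) is Theorem 0.2.1 and case (a) is Theorem 0.3.2. For general $\lambda$, case (b) and the next statement give Theorem 0.3.3.

**Corollary 4.2.2.** *If $\lambda\not\sim\lambda'$, then $\operatorname{Hom}(\mathrm{CS}_\lambda,\mathrm{CS}_{\lambda'})=0$.*

*Proof.* By 4.2.1 and adjunction, it suffices to show that $\operatorname{Hom}(K,K')=0$ when $K\in\mathcal E_c$ is $(H_{x,0},\lambda)$-equivariant and $K'\in\mathcal E_{c,Z_{\lambda'}}$. We may replace $K'$ by $\operatorname{Av}_*K'$. By 1.3.4 and 2.2.3(i),
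$$MS(\operatorname{Av}_*K')\subset Z_{\lambda'}\cap Z_{\lambda,0}=\emptyset.$$
So $\operatorname{Av}_*K'$ is null, and $K$ is left orthogonal to it. ∎

**Remark 4.2.3.** In [HHZ, §1.3], the generators are monodromic complexes that are also equivariant for conjugation by the torus quotient of $I$. Forgetting this equivariance is conservative and has a left adjoint, whose image therefore generates. So the tame character sheaves defined there are those of §0.2, and Corollary 0.2.2 follows.

## 5. Appendix: Closedness of polar subsets

**Proposition 5.1.1.** *The sets $Z_{\lambda,r}$ and $Z_\lambda$ are admissible.*

*Proof.* For $Z=Z_{\lambda,r}$, replace $\lambda$ by $\lambda^r$ and put $\mathfrak d=\{v\ge-r\}\subset\bar F$. For $Z=Z_\lambda$, put $r=0$ and $\mathfrak d=\{v>0\}$. Let $T$ be a maximal torus whose Lie algebra contains $\lambda$, and let $W$ be its geometric Weyl group.

For $\xi\in\mathfrak g$, choose $\xi'\in\mathfrak t_{\mathbb C}\otimes\bar F$ conjugate to $\xi_{ss}$. For $\phi\in\mathfrak t_{\mathbb C}^*$, put
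$$f_{\phi,\xi}(y)=\prod_{w\in W}\big(y-\phi(w\xi')\big).$$
Its coefficients are polynomial in $\xi$ and $\phi$, over a splitting field of $T$. We claim that the following conditions are equivalent.

1. $\xi\in Z$.
2. For all $\phi$, and all $y\in\bar F$ outside the discs $\phi(w\lambda)+\mathfrak d$, we have $v\big(f_{\phi,\xi}(y)/f_{\phi,\lambda}(y)-1\big)>0$.
3. For all $\phi$, the polynomial $f_{\phi,\xi}$ has a root in $\phi(\lambda)+\mathfrak d$.

Assume condition 1, and take $\xi'\in\lambda+\mathfrak t_{\mathbb C}\otimes\mathfrak d$. Each factor of the quotient is $1-\phi(w(\xi'-\lambda))/(y-\phi(w\lambda))$. This gives condition 2.

Assume condition 2. Then all roots of $f_{\phi,\xi}$ lie in the discs. Let $c_i$ be the distinct values of $\phi(w\lambda)$, so that $v(c_i-c_j)<-r$ for $i\ne j$. Let $m_i$ and $m_i'$ be the numbers of roots of $f_{\phi,\lambda}$ and $f_{\phi,\xi}$ in $c_i+\mathfrak d$. The same computation shows that $\prod_i(y-c_i)^{m_i'-m_i}$ is congruent to $1$ outside the discs. Compare $y=c_i+t^{-a}$ with $y=c_i+2t^{-a}$, for $a$ rational and slightly larger than $r$. This gives $2^{m_i'-m_i}=1$, and condition 3 follows.

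Assume condition 3. The finitely many subspaces $\{\phi:\phi(w\xi'-\lambda)\in\mathfrak d\}$ cover $\mathfrak t_{\mathbb C}^*$. So one of them is the whole space, which is condition 1.

Now fix a lattice $\mathfrak a$. Condition 2 is a system of polynomial equations in the complex coordinates of $\xi\in\mathfrak a$. By continuity of roots, condition 3 is unchanged when $\xi\in\mathfrak a$ is translated by a sufficiently deep lattice $\mathfrak b$. The choice of $\mathfrak b$ is uniform in $\phi$, because $\phi$ has complex coefficients. So $Z\cap\mathfrak a$ is the preimage of a closed subset of $\mathfrak a/\mathfrak b$. ∎
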